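\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\s}{\mathbb{S}^{n-1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Reverse Higher-Order Inequalities]{Reverse Higher-Order Isoperimetric Inequalities: From Zhang's Inequality to Ball's}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haddad, Langharst, Putterman, Roysdon and Ye attached to convex bodies $K\subset\R^n$ and $Q\subset\R^m$ a projection body in $\R^{nm}$, and showed that ellipsoids maximize the normalized volume of its polar. We determine the minimizers in the $L^1$ case, for all $n$ and $m$, when $Q$ is a Euclidean ball or is built from balls by products and joins: they are exactly the simplices. For $Q$ a ball, the case $m=1$ is Zhang's projection inequality and the limit $m\to\infty$ is Ball's reverse isoperimetric inequality. We deduce the result from a stronger one, that simplices minimize the volume of the set of affine maps sending $Q$ into $K$. This contains Ball's volume ratio theorem, and shows that simplices minimize the Gowers norms among convex bodies. The proof does not use the Brascamp--Lieb inequality. It symmetrizes the auxiliary body instead of $K$, and then exploits the homogeneity of the Lorentz cone.
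\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A convex body of given volume can have arbitrarily large surface area, so the isoperimetric inequality can be reversed only in an affine invariant form. Two such forms have been known since 1991. We write $\cK^n$ for the set of convex bodies (compact convex sets with non-empty interior) in $\R^n$, $\vol_n$ for volume, $B_2^n$ for the Euclidean unit ball, $\omega_n=\vol_n(B_2^n)$, and $\Delta_n$ for any $n$-dimensional simplex. Let $\partial(K)$ be the least surface area of a volume-preserving affine image of $K\in\cK^n$. \textbf{Ball's reverse isoperimetric inequality} \cite{Ball} states that
\begin{equation}\label{eq:ball}
\frac{\partial(K)^n}{\vol_n(K)^{n-1}}\le \frac{\partial(\Delta_n)^n}{\vol_n(\Delta_n)^{n-1}}.
\end{equation}
Ball derived it from his \textbf{volume ratio theorem}: if $\mathcal{E}(K)$ is the ellipsoid of maximal volume in $K$, then
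\begin{equation}\label{eq:vr}
\frac{\vol_n(\mathcal{E}(K))}{\vol_n(K)}\ge \frac{\vol_n(\mathcal{E}(\Delta_n))}{\vol_n(\Delta_n)}.
\end{equation}
The proof of \eqref{eq:vr} rests on John's theorem and the Brascamp--Lieb inequality.

The second form concerns the polar projection body $\Pi^\circ K$, the unit ball of the norm whose value at $u\in\s$ is the volume of the shadow of $K$ on $u^\perp$. Petty \cite{Petty} showed that ellipsoids maximize $\vol_n(K)^{n-1}\vol_n(\Pi^\circ K)$. \textbf{Zhang's projection inequality} \cite{Zhang} is the opposite bound,
\begin{equation}\label{eq:zhang}
\vol_n(K)^{n-1}\vol_n(\Pi^\circ K)\ge \frac1{n^n}\binom{2n}{n},
\end{equation}
with equality exactly for simplices. Its proofs use the concavity properties of $v\mapsto\vol_n(K\cap(K+v))$; see \cite{GZ}. In this work we show that \eqref{eq:ball}, \eqref{eq:vr} and \eqref{eq:zhang} belong to a single family of sharp inequalities.

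The family lives in the higher-order theory of Haddad, Langharst, Putterman, Roysdon and Ye \cite{HLPRY1,HLPRY2}, which grew out of Schneider's difference bodies \cite{Sch70}. Let $\M_{n,m}$ be the space of real $n\times m$ matrices, $h_Q$ the support function of $Q$, and $\sigma_K$ the surface area measure of $K$.

\begin{definition}[\cite{HLPRY2}]
For $K\in\cK^n$ and $Q\in\cK^m$, the $(L^1,Q)$-projection body $\Pi_QK\subset\M_{n,m}$ has support function
\[
h_{\Pi_QK}(x)=\int_{\s}h_Q(x^tu)\,d\sigma_K(u).
\]
Its polar is $\Pi_Q^\circ K=\{x: h_{\Pi_QK}(x)\le1\}$.
\end{definition}

These bodies do not change when $K$ or $Q$ is translated. It is proved in \cite{HLPRY2} that the affine invariant $\vol_n(K)^{nm-m}\vol_{nm}(\Pi_Q^\circ K)$ is maximized by ellipsoids for every $Q$, and that the same holds for its $L^p$ analogues among origin symmetric ellipsoids. It is also observed there that, for $p>1$, the infimum can be zero, because the origin may approach the boundary of $K$. For $p=1$ there is no such obstruction. The minimum was found in \cite{HLPRY1} when $Q$ is a simplex, and Cartesian products of simplices reduce to that case. To our knowledge it has not been determined for any other $Q$.

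The \emph{join} of $Q_1\in\cK^{m_1}$ and $Q_2\in\cK^{m_2}$ is the convex hull of $Q_1\times\{0\}\times\{0\}$ and $\{0\}\times Q_2\times\{1\}$ in $\R^{m_1+m_2+1}$. Let $\cP$ be the smallest class of convex bodies that contains the Euclidean balls of all dimensions $m\ge0$ and is closed under affine isomorphisms, Cartesian products and joins. It contains the ellipsoids, simplices and parallelotopes, and all cylinders and cones over its members.

\begin{theorem}[The reverse $m$th-order projection inequality]\label{t:zhang}
Let $n,m\ge1$, and let $Q\in\cP$ be $m$-dimensional. For every $K\in\cK^n$,
\[
\vol_n(K)^{nm-m}\vol_{nm}(\Pi^\circ_QK)\ge \vol_n(\Delta_n)^{nm-m}\vol_{nm}(\Pi^\circ_Q\Delta_n),
\]
with equality if and only if $K$ is a simplex. For $Q=B_2^m$, the right-hand side equals $n^{-nm}\binom{nm+n}{n}\beta_{n,m}$, where
\begin{equation}\label{eq:beta}
\beta_{n,m}=\frac{(n!)^{m+1}\,(m!\,\omega_m)^{n+1}\,\Gamma\big(1+\frac{n(m+1)+m}{2}\big)}{\pi^{m/2}\,\Gamma\big((n+1)(m+1)\big)\,\Gamma\big(1+\frac{n(m+1)}2\big)}.
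\end{equation}
\end{theorem}

For $Q=B_2^1$ this is \eqref{eq:zhang}. We will see that, for $Q=B_2^m$, it turns into \eqref{eq:ball} as $m\to\infty$.

Theorem~\ref{t:zhang} is a consequence of a stronger inequality, which corresponds to $p=\infty$. At that endpoint, the polar projection body of \cite{HLPRY2} is $\{x: xQ\subset K\}$, the unit ball of an operator norm. We remove its dependence on the origin by allowing affine maps.

\begin{definition}
For $K\in\cK^n$, $Q\in\cK^m$ and $x\in\M_{n,m}$, set
\[
K\ominus xQ=\{y\in\R^n: y+xQ\subset K\},\qquad g_{K,Q}(x)=\vol_n(K\ominus xQ).
\]
For $\alpha>0$, set
\[
I_\alpha(K,Q)=\frac1{\vol_n(K)^{m+\alpha}}\int_{\M_{n,m}}g_{K,Q}(x)^\alpha\,dx .
\]
\end{definition}

Thus $\vol_n(K)^{m+1}I_1(K,Q)$ is the volume of the set of affine maps $\R^m\to\R^n$ that send $Q$ into $K$. If $Q$ is a simplex, these maps are described by $m+1$ free points of $K$, so $I_1(K,Q)$ does not depend on $K$. In that case $g_{K,Q}$ is the $m$th-order covariogram of \cite{Sch70,HLPRY1}.

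\begin{theorem}[The reverse inequality for affine maps]\label{t:maps}
Let $n,m\ge1$, $\alpha\ge1$, and let $Q\in\cP$ be $m$-dimensional. For every $K\in\cK^n$,
\[
I_\alpha(K,Q)\ge I_\alpha(\Delta_n,Q).
\]
Unless $\alpha=1$ and $Q$ is a simplex, there is equality if and only if $K$ is a simplex. Moreover, $I_1(\Delta_n,B_2^m)=\beta_{n,m}$.
\end{theorem}

\begin{corollary}\label{c:ball}
As $m\to\infty$, the inequalities of Theorems~\ref{t:zhang} and~\ref{t:maps}, with $Q=B_2^m$ and $\alpha=1$, yield \eqref{eq:ball} and \eqref{eq:vr}, respectively.
\end{corollary}

This proof of Ball's theorems uses neither John's decomposition of the identity nor the Brascamp--Lieb inequality. Its analytic input is Steiner symmetrization, in the form of the Rogers--Brascamp--Lieb--Luttinger inequality. Symmetrization is usually applied to $K$, where it leads to ellipsoids. We apply it to an auxiliary body $L\subset\R^m$, inside a functional of $K$ and $L$ which can be computed exactly when \emph{either} body is a simplex. Rounding $L$ increases the functional for every $K$, but leaves it unchanged when $K$ is a simplex. This is what singles out simplices as minimizers.

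When $Q$ is a cube, Theorem~\ref{t:maps} concerns the Gowers norms
\[
\|f\|_{U^m}^{2^m}=\int_{(\R^n)^{m+1}}\prod_{\varepsilon\in\{0,1\}^m}f\Big(y+\sum_{j}\varepsilon_jx_j\Big)\,dy\,dx_1\cdots dx_m .
\]
Among indicator functions of sets of given volume they are maximized by ellipsoids; see Christ \cite{Christ}. For convex bodies we obtain the opposite bound.

\begin{corollary}\label{c:gowers}
For $m\ge2$ and $K\in\cK^n$,
\[
\|1_K\|_{U^m}^{2^m}\ge\frac{n!}{(nm+n)!}\Big(\frac{(2n)!}{n!}\Big)^m\vol_n(K)^{m+1},
\]
with equality if and only if $K$ is a simplex.
\end{corollary}

The reverse problem for centrally symmetric bodies is recorded as open in \cite{HLPRY2}, even for $m=1$. Li and Huang \cite{LH} have just settled the case $m=1$, with a computer-assisted proof. Symmetrization in the auxiliary variable carries their theorem over to every order. This is the only place where we use their work.

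\begin{theorem}\label{t:sym}
Let $n\ge2$ and $m\ge1$. For every centrally symmetric $K\in\cK^n$,
\[
\vol_n(K)^{nm-m}\vol_{nm}(\Pi^\circ_{B_2^m}K)\ge\frac1{(nm)!}\Big(\frac{m!\,\omega_m}{2^m}\Big)^n,
\]
with equality if and only if $K$ is a parallelotope.
\end{theorem}

Our results fall short of a solution of the reverse problem for every $Q$. We show in Section~\ref{sec:open} that extending Theorem~\ref{t:maps} to cross-polytopes would already prove the F\'ary--R\'edei conjecture. We also make no claim about Schneider's conjecture \cite{Sch70} on the minimal volume of the $m$th-order difference body, which concerns the opposite end $\alpha\to0$.

Several ingredients come from earlier work. The passage from $I_1$ to the polar projection body follows Gardner and Zhang \cite{GZ} and its higher-order form in \cite{HLPRY1}. Passing from $K$ to the cone over $K$ is a step in Ball's proof \cite{Ball}. Symmetrization of the target of an operator norm, for the purpose of upper bounds, appears in \cite{HLPRY2} and in the work of Haddad \cite{Haddad}.

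This paper is organized as follows. Section~\ref{sec:geo} lists the results we quote. Section~\ref{sec:prelim} compares the functionals $I_\alpha$ with one another and with $\Pi^\circ_QK$. Section~\ref{sec:main} treats the Euclidean ball and proves Theorems~\ref{t:zhang}, \ref{t:maps} and~\ref{t:sym}. Section~\ref{sec:app} contains the applications.

\section{Geometric notions}\label{sec:geo}

We refer to \cite{Sch} for background. Minkowski's first inequality states that, for $K,L\in\cK^n$,
\begin{equation}\label{eq:mink}
\int_{\s}h_L\,d\sigma_K\ge n\vol_n(K)^{\frac{n-1}n}\vol_n(L)^{\frac1n}.
\end{equation}
There is equality when $L$ is a homothet of $K$. The Rogers--Shephard inequality \cite{RS} states that $\vol_n(K-K)\le\binom{2n}n\vol_n(K)$, with equality exactly for simplices. We use its equality case through the covariogram $g_K(v)=\vol_n(K\cap(K+v))$.

\begin{lemma}\label{l:simplex}
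Let $K\in\cK^n$. Suppose that, for every $v\in\R^n$, there is $c(v)\ge0$ such that $g_K(rv)=\vol_n(K)(1-rc(v))_+^n$ for all $r>0$. Then $K$ is a simplex.
\end{lemma}

\begin{proof}
The function $g_K$ is positive exactly on the interior of $K-K$, so $c$ is the gauge of $K-K$. Fubini's theorem and polar coordinates give
\[
\vol_n(K)^2=\int_{\R^n} g_K=\vol_n(K)\vol_n(K-K)\binom{2n}{n}^{-1}.
\]
This is equality in the Rogers--Shephard inequality.
\end{proof}

For a measurable $f\ge0$ on $\R^m$, let $f^*$ be its symmetric decreasing rearrangement. The Rogers--Brascamp--Lieb--Luttinger inequality \cite{Rogers,BLL} states that, for $\ell_1,\dots,\ell_k\in\R^d$ and $f_1,\dots,f_k\ge0$,
\begin{equation}\label{eq:bll}
\int_{\M_{d,m}}\prod_{i=1}^kf_i(Y^t\ell_i)\,dY\le\int_{\M_{d,m}}\prod_{i=1}^kf_i^*(Y^t\ell_i)\,dY .
\end{equation}
No symmetry is required of the $f_i$ or of the $\ell_i$. We also use Pr\'ekopa's theorem \cite{Prekopa}, that marginals of log-concave functions are log-concave.

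The theorem of Li and Huang \cite[Theorem 1.1]{LH} states that, for $n\ge2$ and centrally symmetric $K\in\cK^n$,
\begin{equation}\label{eq:lh}
\vol_n(K)^{n-1}\vol_n(\Pi^\circ K)\ge\frac{2^n}{n!},
\end{equation}
with equality exactly for parallelotopes.

Finally, for $K\in\cK^n$ we write
\[
C=\{(y,t)\in\R^n\times[0,\infty): y\in tK\}
\]
for the cone over $K$, and $C^*=\{\ell:\langle s,\ell\rangle\ge0\text{ for all }s\in C\}$ for its dual. The last coordinate of $s\in\R^{n+1}$ is denoted by $\bar s$. We set
\[
\mathsf v=\int_Ce^{-\bar s}\,ds=n!\vol_n(K).
\]

\section{Preliminaries on the $m$th-Order Covariogram}\label{sec:prelim}

\subsection{Connection with the projection body}
The quantity $I_\alpha(K,Q)$ is invariant under affine isomorphisms applied to $K$. Applying one to $Q$ multiplies it by a constant that does not depend on $K$. For real $\alpha>0$, binomial coefficients are understood through the Gamma function, and we put
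\[
J_\alpha(K,Q)=\binom{nm+n\alpha}{nm}I_\alpha(K,Q).
\]
The next proposition is known for $Q$ a segment \cite{GZ} or a simplex \cite{HLPRY1}. The argument extends to every $Q$.

\begin{proposition}\label{p:mono}
Let $n,m\ge1$, $K\in\cK^n$ and $Q\in\cK^m$. For $0<\alpha<\alpha'$,
\[
J_\alpha(K,Q)\le J_{\alpha'}(K,Q)\le n^{nm}\vol_n(K)^{nm-m}\vol_{nm}(\Pi^\circ_QK).
\]
If $K$ is a simplex, both inequalities are equalities. Otherwise the first one is strict.
\end{proposition}

\begin{proof}
Put $N=nm$ and $\varphi=(g_{K,Q}/\vol_n(K))^{1/n}$. This function is continuous, has compact support, and satisfies $\varphi\le\varphi(0)=1$. Since
\[
(1-\lambda)(K\ominus xQ)+\lambda(K\ominus x'Q)\subset K\ominus\big((1-\lambda)x+\lambda x'\big)Q,
\]
the Brunn--Minkowski inequality shows that $\varphi$ is concave on its support. For $0<t<1$, the set $E_t=\{\varphi\ge1-t\}$ is therefore a convex body, and $(t/t')E_{t'}\subset E_t$ for $t<t'<1$. Hence
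\[
w(t)=t^{-N}\vol_N(E_t)
\]
is non-increasing. By the layer-cake formula,
\begin{equation}\label{eq:layer}
\vol_n(K)^mJ_\alpha(K,Q)=\binom{N+n\alpha}{N}\int_0^1 n\alpha(1-t)^{n\alpha-1}t^Nw(t)\,dt .
\end{equation}
The right-hand side is the mean of $w$ under the Beta distribution with parameters $N+1$ and $n\alpha$. The ratio of the densities for $\alpha'$ and $\alpha$ is strictly decreasing in $t$. Chebyshev's association inequality gives $J_\alpha\le J_{\alpha'}$, with equality only if $w$ is constant.

Suppose that $w$ is constant. Then $E_t=tE$ for a convex body $E$, so $\varphi=(1-\|\cdot\|_E)_+$, where $\|\cdot\|_E$ is the gauge of $E$. Choose $\theta\in\R^m$ with $h_Q(\theta)+h_Q(-\theta)=1$. For $x=v\theta^t$, the set $xQ$ is a translate of $[0,v]$, and so $g_{K,Q}(x)=g_K(v)$. Lemma~\ref{l:simplex} shows that $K$ is a simplex.

For the second inequality, let $\varphi(x)>0$ and $L=K\ominus xQ$. We have $L+xQ\subset K$, and $h_{xQ}(u)=h_Q(x^tu)$. Integrating support functions against $\sigma_K$ and using \eqref{eq:mink}, we obtain
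\begin{equation}\label{eq:tangent}
n\vol_n(K)\varphi(x)+h_{\Pi_QK}(x)\le n\vol_n(K).
\end{equation}
Thus $E_t\subset t\,n\vol_n(K)\,\Pi^\circ_QK$. This bounds $w$, and the inequality follows from \eqref{eq:layer}.

Finally, let $K$ be a simplex. Moving each facet of $K$ inwards by $h_{xQ}(u)$, where $u$ is its outer unit normal, produces $K\ominus xQ$. This set is a homothet of $K$ with ratio $1-h_{\Pi_QK}(x)/(n\vol_n(K))$ when that number is positive, and has volume zero otherwise. So $E_t=t\,n\vol_n(K)\,\Pi^\circ_QK$ for every $t$, and equality holds throughout.
\end{proof}

\subsection{Products and joins}
We say that $Q\in\cK^m$ is \emph{admissible} if $I_1(K,Q)\ge I_1(\Delta_n,Q)$ for all $n$ and all $K\in\cK^n$. We say that it is \emph{strictly admissible} if, in addition, equality holds only when $K$ is a simplex. A point, for which $I_1=1$, and a segment are admissible.

\begin{proposition}\label{p:closure}
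Let $Q_1\in\cK^{m_1}$ and $Q_2\in\cK^{m_2}$ be admissible.
\begin{enumerate}
\item Their join is admissible. It is strictly admissible if $Q_1$ or $Q_2$ is.
\item If $m_1,m_2\ge1$, then $Q_1\times Q_2$ is strictly admissible, and
\begin{equation}\label{eq:prod}
I_1(\Delta_n,Q_1\times Q_2)=I_1(\Delta_n,Q_1)\,I_{m_1+1}(\Delta_n,Q_2).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
An affine map on the join is determined by its restrictions to the two pieces. These restrictions are arbitrary, and the correspondence preserves volume. The map sends the join into $K$ exactly when both restrictions have values in $K$. Hence $I_1$ of the join is $I_1(K,Q_1)I_1(K,Q_2)$, which proves (1).

For (2), note that $y+x_1Q_1+x_2Q_2\subset K$ means $y+x_1Q_1\subset K\ominus x_2Q_2$. Integrating first in $(y,x_1)$, we find
\begin{align*}
\vol_n(K)^{m_1+m_2+1}I_1(K,Q_1\times Q_2)
&=\int I_1(K\ominus x_2Q_2,Q_1)\,g_{K,Q_2}(x_2)^{m_1+1}dx_2\\
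&\ge I_1(\Delta_n,Q_1)\int g_{K,Q_2}(x_2)^{m_1+1}dx_2 ,
\end{align*}
where both integrals are over $\{g_{K,Q_2}>0\}$. That is,
\[
I_1(K,Q_1\times Q_2)\ge I_1(\Delta_n,Q_1)\,I_{m_1+1}(K,Q_2).
\]
For a simplex this is an equality, because $K\ominus x_2Q_2$ is again a simplex. This proves \eqref{eq:prod}. By Proposition~\ref{p:mono} and the admissibility of $Q_2$,
\[
J_{m_1+1}(K,Q_2)\ge J_1(K,Q_2)\ge J_1(\Delta_n,Q_2)=J_{m_1+1}(\Delta_n,Q_2),
\]
and the first inequality is strict unless $K$ is a simplex.
\end{proof}

\section{On Reverse $m$th-Order Isoperimetric Inequalities}\label{sec:main}

\subsection{Symmetrization in the auxiliary variable}
It remains to show that Euclidean balls are admissible. We do this through a functional on cones.

\begin{definition}
For $K\in\cK^n$ and $L\in\cK^m$, set
\[
W(K,L)=\int_Ce^{-\bar s}\,\vol\big\{Y\in\M_{n+1,m}: Y^t\ell\in\langle s,\ell\rangle L\text{ for all }\ell\in C^*\big\}\,ds
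\]
and
\[
R(K,L)=\frac{W(K,L)}{\mathsf v^{m+1}\,\big(m!\vol_m(L)\big)^{n+1}}.
\]
\end{definition}

\begin{lemma}\label{l:R}
The functional $R$ has the following properties.
\begin{enumerate}
\item $R(K,L)\le R(K,B_2^m)$ for all $K$ and $L$.
\item If $K$ is a simplex, then $R(K,L)=1$ for all $L$.
\item If $L'=\{(z,t)\in\R^m\times[0,1]: z\in(1-t)L\}$ is the pyramid over $L$, then $R(K,L')=R(K,L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $s$ in the interior of $C$. Let $\ell_1,\ell_2,\dots$ be a dense sequence of non-zero vectors in $C^*$. Apply \eqref{eq:bll} to the indicator functions of the sets $\langle s,\ell_i\rangle L$ for $i\le k$, and let $k\to\infty$. The volumes are finite as soon as $\ell_1,\dots,\ell_k$ span $\R^{n+1}$, so they converge to the volumes of the full intersections. Hence the integrand of $W(K,L)$ does not decrease when $L$ is replaced by the centered ball of the same volume. Since $W(K,\lambda L)=\lambda^{m(n+1)}W(K,L)$ for $\lambda>0$, the claim follows.

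(2) The cone $C^*$ is generated by a basis $\ell_1,\dots,\ell_{n+1}$, which we normalize so that $\sum_i\langle s,\ell_i\rangle=\bar s$. Let $\delta$ be the absolute value of its determinant. By convexity of $L$, only the constraints given by the $\ell_i$ matter. In the coordinates $\langle s,\ell_i\rangle$ and $Y^t\ell_i$ the integrals factor. We get $\mathsf v=\delta^{-1}$ and
\[
W(K,L)=\delta^{-(m+1)}\Big(\int_0^\infty e^{-t}t^m\vol_m(L)\,dt\Big)^{n+1}.
\]

(3) Write a matrix in $\M_{n+1,m+1}$ as $(Y,y)$, where $y$ is its last column. The constraints for $L'$ say that $y\in C$, that $s-y\in C$, and that $Y^t\ell\in\langle s-y,\ell\rangle L$ for all $\ell\in C^*$. Taking $y$ and $s-y$ as variables gives $W(K,L')=\mathsf v\,W(K,L)$. It remains to note that $(m+1)!\vol_{m+1}(L')=m!\vol_m(L)$.
\end{proof}

The computation in (3) also shows that $R(K,L)=1$ when $L$ is the standard simplex. Together with (1), this already gives $R(K,B_2^m)\ge1$. To obtain the equality case as well, we compare with a square.

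\begin{lemma}\label{l:square}
For every $K\in\cK^n$ we have $R(K,[0,1]^2)\ge1$, with equality only if $K$ is a simplex.
\end{lemma}

\begin{proof}
For $x\in\R^{n+1}$, define $G(x)$ and $S(x)$ by
\[
\mathsf v\,e^{-G(x)}=\int_{C\cap(C+x)}e^{-\bar a}\,da,\qquad S(x)=G(x)+G(-x).
\]
The function $G$ is finite, non-negative and zero at the origin. It is convex by Pr\'ekopa's theorem. A translation gives $G(-x)=G(x)-\bar x$.

Let $a$ and $c$ be the columns of $Y$. The constraints for the square say that $a$, $c$, $s-a$ and $s-c$ lie in $C$. In the variables $a$, $x=a-c$ and $b=s-a$, they become $a\in C\cap(C+x)$ and $b\in C\cap(C-x)$. Therefore
\[
W(K,[0,1]^2)=\mathsf v^2\int_{\R^{n+1}}e^{-S(x)}\,dx .
\]
On the other hand, $S(x)/2=G(x)-\bar x/2$, and so
\[
\int_{\R^{n+1}}e^{-S(x)/2}\,dx=\frac1{\mathsf v}\int_C\int_Ce^{-\bar a/2-\bar c/2}\,da\,dc=4^{n+1}\mathsf v .
\]
Convexity gives $S(x)\le S(2x)/2$. Hence $\int e^{-S}\ge2^{n+1}\mathsf v$, which is the inequality.

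Suppose there is equality. Then $S(2x)=2S(x)$ for all $x$, and thus $G(2x)=2G(x)$ for all $x$. Since $G$ is convex and $G(0)=0$, it is positively homogeneous. Fix $u\in\R^n$ and put $\gamma=G(u,0)$. For every $\lambda>0$, the definition of $G(\lambda u,0)$ reads
\[
\int_0^\infty t^n g_K(\lambda u/t)\,e^{-t}\,dt=n!\vol_n(K)\,e^{-\lambda\gamma}.
\]
Substituting $t=\lambda r$, we can write this as
\[
\int_0^\infty r^ng_K(u/r)\,e^{-\lambda r}\,dr=\vol_n(K)\int_0^\infty(r-\gamma)_+^n\,e^{-\lambda r}\,dr .
\]
By uniqueness of the Laplace transform, $g_K(u/r)=\vol_n(K)(1-\gamma/r)_+^n$ for all $r>0$. Lemma~\ref{l:simplex} completes the proof.
\end{proof}

We now return from cones to bodies. For a general $L$, the functional $W(K,L)$ is an average of $I_1(K,Q)$ over a family of projectively equivalent bodies $Q$. When $L$ is a ball, all of them are ellipsoids, and the average collapses to a single term.

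\begin{lemma}\label{l:lorentz}
For every $K\in\cK^n$ and $m\ge1$,
\[
I_1(K,B_2^m)=\beta_{n,m}\,R(K,B_2^m).
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\{(z,\tau)\in\R^m\times\R:|z|\le\tau\}$ be the Lorentz cone, which is self-dual. By duality, $|Y^t\ell|\le\langle s,\ell\rangle$ holds for all $\ell\in C^*$ if and only if $s+YB_2^m\subset C$. This says that the matrix $X=(Y,s)\in\M_{n+1,m+1}$ maps $\Lambda$ into $C$.

We now split $X$ by rows instead of columns. Let $X'\in\M_{n,m+1}$ consist of its first $n$ rows, and let $f=(z,\tau)$ be its last row, so that $\tau=\bar s$. Then $X\Lambda\subset C$ if and only if $f\in\Lambda$ and
\begin{equation}\label{eq:rows}
X'w\in\langle f,w\rangle K\qquad\text{for all }w\in\Lambda .
\end{equation}
Let $\Phi(f)$ be the volume of the set of $X'$ satisfying \eqref{eq:rows}. Then
\[
W(K,B_2^m)=\int_\Lambda e^{-\tau}\,\Phi(z,\tau)\,dz\,d\tau .
\]

Let $e=(0,1)\in\R^m\times\R$. For $f=e$ and $X'=(x,y)$, condition \eqref{eq:rows} says $y+xB_2^m\subset K$. Thus $\Phi(e)=\vol_n(K)^{m+1}I_1(K,B_2^m)$.

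Every $f$ in the interior of $\Lambda$ has the form $\lambda A^te$, where $\lambda=(\tau^2-|z|^2)^{1/2}$ and $A$ is a Lorentz transformation with $A\Lambda=\Lambda$ and $\det A=1$. A matrix $X'$ satisfies \eqref{eq:rows} for $f$ exactly when $\lambda^{-1}X'A^{-1}$ satisfies it for $e$. Hence $\Phi(f)=\lambda^{n(m+1)}\Phi(e)$. Writing $z=\tau\zeta$, we obtain
\begin{align*}
\frac{W(K,B_2^m)}{\Phi(e)}
&=\Gamma\big((n+1)(m+1)\big)\int_{B_2^m}(1-|\zeta|^2)^{\frac{n(m+1)}2}d\zeta\\
&=\Gamma\big((n+1)(m+1)\big)\,\frac{\pi^{m/2}\,\Gamma\big(1+\frac{n(m+1)}2\big)}{\Gamma\big(1+\frac{n(m+1)+m}2\big)} .
\end{align*}
The claim follows from \eqref{eq:beta} and the definition of $R$.
\end{proof}

\begin{proposition}\label{p:ball}
For $m\ge2$, the ball $B_2^m$ is strictly admissible. For all $m\ge1$, $I_1(\Delta_n,B_2^m)=\beta_{n,m}$.
\end{proposition}

\begin{proof}
The value at a simplex follows from Lemma~\ref{l:lorentz} and Lemma~\ref{l:R}(2). For $m\ge2$, let $L\in\cK^m$ be obtained from $[0,1]^2$ by taking a pyramid $m-2$ times. By Lemmas~\ref{l:lorentz}, \ref{l:R} and~\ref{l:square},
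\[
\frac{I_1(K,B_2^m)}{\beta_{n,m}}=R(K,B_2^m)\ge R(K,L)=R(K,[0,1]^2)\ge1 .
\]
The last inequality is strict unless $K$ is a simplex.
\end{proof}

\subsection{The reverse inequalities}

\begin{proof}[Proof of Theorem~\ref{t:maps}]
By Propositions~\ref{p:ball} and~\ref{p:closure}, every $Q\in\cP$ is admissible. Balls of dimension at most one are simplices, and a join of simplices is a simplex. Induction on the construction of $Q$ therefore shows that $Q$ is strictly admissible unless it is a simplex. This is the case $\alpha=1$.

For $\alpha>1$, Proposition~\ref{p:mono} gives
\[
J_\alpha(K,Q)\ge J_1(K,Q)\ge J_1(\Delta_n,Q)=J_\alpha(\Delta_n,Q),
\]
and the first inequality is strict unless $K$ is a simplex. The value of $I_1(\Delta_n,B_2^m)$ was found in Proposition~\ref{p:ball}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zhang}]
By Proposition~\ref{p:mono} and Theorem~\ref{t:maps},
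\begin{align*}
n^{nm}\vol_n(K)^{nm-m}\vol_{nm}(\Pi^\circ_QK)&\ge J_2(K,Q)\ge J_1(\Delta_n,Q)\\
&=n^{nm}\vol_n(\Delta_n)^{nm-m}\vol_{nm}(\Pi^\circ_Q\Delta_n).
\end{align*}
The second inequality is strict unless $K$ is a simplex. For $Q=B_2^m$, we have $J_1(\Delta_n,Q)=\binom{nm+n}{n}\beta_{n,m}$.
\end{proof}

\subsection{Centrally symmetric bodies}

\begin{proof}[Proof of Theorem~\ref{t:sym}]
For every $Q$, polar coordinates give
\begin{equation}\label{eq:exp}
(nm)!\,\vol_{nm}(\Pi^\circ_QK)=\int_{\M_{n,m}}\exp\Big(-\int_{\s}h_Q(x^tu)\,d\sigma_K(u)\Big)dx .
\end{equation}
For $Q=[-1,1]^m$ we have $h_Q=\|\cdot\|_1$, and the integral factors over the columns of $x$. By Cauchy's projection formula, it equals $\big(2^{-n}n!\vol_n(\Pi^\circ K)\big)^m$.

For $a>0$, the rearrangement of $e^{-a\|z\|_1}$ on $\R^m$ is $e^{-a\kappa|z|}$, where $\kappa^m=m!\,\omega_m/2^m$. If $K$ is a polytope, then $\sigma_K$ is discrete, and \eqref{eq:bll} applied to \eqref{eq:exp} yields
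\[
\big(2^{-n}n!\vol_n(\Pi^\circ K)\big)^m\le\kappa^{-nm}(nm)!\,\vol_{nm}(\Pi^\circ_{B_2^m}K).
\]
Both sides are continuous in $K$, so this holds for every convex body. Multiplying by $\vol_n(K)^{nm-m}$ and using \eqref{eq:lh} proves the inequality, and shows that equality forces $K$ to be a parallelotope.

Conversely, for $K=[0,1]^n$ and $Q=B_2^m$, the integral in \eqref{eq:exp} factors over the rows of $x$. It equals $\big(\int_{\R^m}e^{-2|z|}dz\big)^n=\kappa^{nm}$, so equality holds. By affine invariance it holds for every parallelotope.
\end{proof}

\section{Extremal Cases and Applications}\label{sec:app}

\subsection{Ball's inequalities}

\begin{proof}[Proof of Corollary~\ref{c:ball}]
Fix $n$ and let $m>n$. For $x\in\M_{n,m}$ and $A=xx^t$, we have $xB_2^m=A^{1/2}B_2^n$ and $|x^tu|=|A^{1/2}u|$. The map $x\mapsto xx^t$ pushes Lebesgue measure forward to the measure
\[
c_{n,m}(\det A)^{\frac{m-n-1}2}\,dA
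\]
on positive definite matrices, where $c_{n,m}$ depends only on $n$ and $m$; see \cite[Theorem 2.1.14]{Muirhead}. Consequently,
\begin{align*}
\vol_{nm}(\Pi^\circ_{B_2^m}K)&=c_{n,m}\int_{D_1}(\det A)^{\frac{m-n-1}2}\,dA,\\
\vol_n(K)^{m+1}I_1(K,B_2^m)&=c_{n,m}\int_{D_2}(\det A)^{\frac{m-n-1}2}\,dA\,dy,
\end{align*}
where
\[
D_1=\Big\{A:\int_{\s}|A^{1/2}u|\,d\sigma_K(u)\le1\Big\},\qquad
D_2=\big\{(A,y):y+A^{1/2}B_2^n\subset K\big\}.
\]
These sets are bounded and do not depend on $m$. Replacing $A$ by $(1-\varepsilon)A$ moves any of their points into the interior. So the $m$th roots of the two integrals converge to the maximum of $(\det A)^{1/2}$ over $D_1$ and $D_2$, respectively.

The maximum over $D_2$ is $\vol_n(\mathcal E(K))/\omega_n$. If $T$ is positive definite with $\det T=1$, then $\int|Tu|\,d\sigma_K(u)$ is the surface area of $T^{-1}K$. Hence the maximum over $D_1$ is $\partial(K)^{-n}$.

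The constant $c_{n,m}$ cancels from both sides of the inequalities in Theorems~\ref{t:zhang} and~\ref{t:maps}. Taking $m$th roots and letting $m\to\infty$ gives \eqref{eq:ball} and \eqref{eq:vr}.
\end{proof}

\subsection{Gowers norms}

\begin{proof}[Proof of Corollary~\ref{c:gowers}]
A parallelepiped lies in $K$ exactly when its vertices do. Hence
\[
\|1_K\|_{U^m}^{2^m}=\vol_n(K)^{m+1}I_1(K,[0,1]^m),
\]
and Theorem~\ref{t:maps} applies. It remains to compute the constant. We have $I_1(\Delta_n,[0,1])=1$, so Proposition~\ref{p:mono} gives $I_j(\Delta_n,[0,1])=\binom{2n}n/\binom{nj+n}n$. By \eqref{eq:prod},
\[
I_1(\Delta_n,[0,1]^m)=\prod_{j=1}^m\frac{\binom{2n}n}{\binom{nj+n}n}=\frac{n!}{(nm+n)!}\Big(\frac{(2n)!}{n!}\Big)^m .\qedhere
\]
\end{proof}

\subsection{Other choices of $Q$}\label{sec:open}
It is natural to ask whether every convex body is admissible. By Proposition~\ref{p:mono}, a positive answer would extend Theorem~\ref{t:zhang} to every $Q$. The following observation indicates the difficulty. The Kovner--Besicovitch measure of symmetry of $K$ is
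\[
\mu(K)=\max_{y\in K}\frac{\vol_n\big(K\cap(2y-K)\big)}{\vol_n(K)} .
\]
The conjecture that simplices minimize it goes back to F\'ary and R\'edei \cite{FR}.

\begin{proposition}
If the cross-polytope $B_1^m$ is admissible for infinitely many $m$, then $\mu(K)\ge\mu(\Delta_n)$ for all $n$ and all $K\in\cK^n$.
\end{proposition}

\begin{proof}
We have $y+xB_1^m\subset K$ exactly when each column of $x$ lies in $(K-y)\cap(y-K)$. Therefore
\[
I_1(K,B_1^m)=\frac1{\vol_n(K)}\int_K\Big(\frac{\vol_n(K\cap(2y-K))}{\vol_n(K)}\Big)^mdy ,
\]
and $I_1(K,B_1^m)^{1/m}\to\mu(K)$ as $m\to\infty$.
\end{proof}

\end{document}
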